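\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}

\title[Rank three bundles on $\PP^4$]{Rank three bundles on $\PP^4$, singular monads, and Schwarzenberger's conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which topological complex vector bundles of rank three on $\PP^4$ have an algebraic structure. We show that all of them do when the discriminant $3c_2-c_1^2$ is $0$, $1$ or $3$ modulo $4$. In these three classes, Schwarzenberger's congruences are therefore the only restrictions on the Chern classes of an algebraic bundle. The remaining class is left open. We first realize the Chern classes by a monad that degenerates at finitely many points, and then remove the singular points by changing a single transition function.
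\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a topological complex vector bundle of rank three on $\PP^4$, and regard its Chern classes as integers. Schwarzenberger \cite[Appendix One]{Hir} found that they satisfy
\begin{equation}\label{eqn:S}
\begin{gathered}
c_1c_2\equiv c_3 \pmod 2,\\
c_2(c_2+1-3c_1-2c_1^2)+c_3(2c_1+3)\equiv 0\pmod{12}.
\end{gathered}
\end{equation}
It is an old problem to decide which topological bundles on $\PP^n$ are algebraic (see \cite[I.6]{OSS}). For $n\le 3$ they all are, by work of Schwarzenberger \cite{Sch}, Horrocks \cite{H68}, Atiyah and Rees \cite{AR}, and Vogelaar \cite{Vo}. In this paper we treat rank three on $\PP^4$. Put $\Delta(E)=3c_2-c_1^2$, a number which does not change when $E$ is twisted by a line bundle. Our result is
\begin{equation}\label{eqn:main}
\Delta(E)\not\equiv 2 \pmod 4\quad\Longrightarrow\quad E\text{ has an algebraic structure.}
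\end{equation}
No inequality on the Chern classes is assumed. For example, there are algebraic bundles with $(c_1,c_2,c_3)=(0,0,4)$ and $(0,-1,4)$. We do not settle the case $\Delta\equiv2\pmod4$; Remark \ref{rem:limit} explains what stops the method.

Indecomposable rank three bundles on $\PP^4$ were constructed by Tango \cite{Ta}, by Horrocks \cite{H78} (who works on $\PP^5$), by Abo, Decker and Sasakura \cite{ADS}, and by Kumar, Peterson and Rao \cite{KPR}. Weighted versions of the first two are studied in \cite{Ca} and \cite{AO}. These are special families, and we know of no published general existence theorem with prescribed Chern classes. Asok, Bachmann and Hopkins \cite{ABH} have announced that every topological bundle becomes algebraic on the affine Jouanolou device over $\PP^n$, but such a structure need not descend to $\PP^n$.

Our bundles are obtained as follows. Kumar, Peterson and Rao build bundles on $\PP^4$ from rank two bundles on $\PP^3$ that are generated by four sections. Four general sections fail to generate at finitely many points, so such input is scarce. We use a monad of a similar kind, but we allow the sections to fail. This gives enough freedom to prescribe the Chern classes, at the cost of finitely many singular points. We arrange that each singular point is doubled in one direction and tripled in another, and we show that such points can all be smoothed at once. The first of our two local models was suggested by Horrocks' bundle \cite{H78}, although the proofs make no use of that bundle.

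In Section \ref{sec:main} we state the theorems and deduce \eqref{eqn:main}. We construct the monads in Section \ref{sec:monads}, prove the local smoothing theorem in Section \ref{sec:local}, and smooth the monads in Section \ref{sec:global}. An appendix contains a lemma on roots of congruences.

\section{The main results and algebraization}\label{sec:main}

\subsection{Statement of the theorems}

We work over $\C$. The \emph{Chern polynomial} of a rank three bundle is $p(z)=z^3-c_1z^2+c_2z-c_3$, and similarly in other ranks. If $z_1,z_2,z_3$ are its roots, then \eqref{eqn:S} says that $\sum_i\binom{z_i}{k}\in\Z$ for $k\le4$. Twisting the bundle translates $p$ and preserves this condition. We write $p[a,b]$ for the polynomial $(p(a)-p(b))/(a-b)$.

\begin{thm}[Algebraization]\label{thm:main}
Let $c_1,c_2,c_3$ be integers satisfying \eqref{eqn:S}, with $3c_2-c_1^2\not\equiv2\pmod4$. Then they are the Chern classes of an algebraic vector bundle of rank three on $\PP^4$. Every topological rank three bundle with these Chern classes has an algebraic structure.
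\end{thm}

A \emph{type} is a triple of integers $(\epsilon,j,n)$ with
\[
\epsilon\in\{1,2\},\quad j\in\{0,1\},\quad n\ge20,\quad \epsilon n\text{ even},\quad n\equiv2j\pmod3 .
\]
\emph{Numerical data} of this type are integers $d,e_1,e_2,e_3,\kappa,\nu,\lambda$ with $\kappa>0$, $e_2-e_1=n\nu$ and $\frac34\kappa^2<\lambda<\kappa^2$, which satisfy the congruences of Table \ref{table}. There and below,
\[
h=\kappa+\nu,\qquad t=e_3-e_2+h,\qquad r=t+h-d .
\]
Let $q(z)$ be the monic quadratic polynomial with $q(e_1)=n\lambda$ and $q[e_1,e_2]=h$.

\begin{table}[ht]
\[
\begin{array}{|c|l|}\hline
\epsilon=1& t\text{ and }\kappa\text{ are even}\\ \hline
\epsilon=2& t\text{ and }\lambda\text{ are even, }\kappa\text{ is odd}\\ \hline\hline
j=0& r\equiv0\pmod 3\\ \hline
j=1& t\equiv0\text{ and }r\equiv\nu\pmod 3\\ \hline
\end{array}
\]
\caption{Congruences on the numerical data.}\label{table}
\end{table}

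\begin{thm}[Existence]\label{thm:exist}
For each type there is an $\eta>0$ with the following property. If numerical data of that type satisfy
\begin{equation}\label{eqn:size}
\max\bigl\{\kappa,\ |e_1|,\ |d-\tfrac12n^2h|,\ |e_3-(n^2-n)h|\bigr\}\le\eta h,
\end{equation}
then there is an algebraic rank three bundle on $\PP^4$ with Chern polynomial
\[
(z-e_1)(z-e_2)(z-e_3)+2d\,q(z).
\]
\end{thm}

The third theorem is local. Let $R$ be a regular domain containing $\C$, and let $P,g,x,y,\beta,u\in R$, where $P$ and $g$ are nonzero and have no common zero in codimension one. Let $M$ be the $R$-module of triples $(\phi_1,\phi_2,\phi_3)\in R[1/P]^3$ such that
\begin{equation}\label{eqn:M}
\begin{pmatrix}
1&\dfrac{2u}{Pg}&\dfrac{x}{P^2g^2}-\dfrac{y}{Pg^4}+\dfrac{u\beta}{P^2g^3}\\[2.5ex]
0&1&\dfrac{\beta}{Pg^2}\\[2ex]
0&0&1
\end{pmatrix}
\begin{pmatrix}\phi_1\\ \phi_2\\ \phi_3\end{pmatrix}\in R[1/g]^3 .
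\end{equation}
This is the module of sections of a vector bundle on the complement of $\{P=g=0\}$, so it is finitely generated and reflexive.

\begin{thm}[Local Smoothing]\label{thm:local}
Suppose that
\begin{equation}\label{eqn:star}
\beta^2=\gamma P\quad\text{and}\quad\beta\gamma\in(P,g)\quad\text{for some }\gamma\in R.
\end{equation}
Then $M$ is free at every prime that contains $u$ and does not contain $y$. Moreover, $M$ is free if $u$ is a unit and one of the following holds:
\begin{enumerate}
\item[(I)] $P=f^3$ and $\beta=(\text{unit})\cdot f^2$ for some $f\in R$;
\item[(II)] $P=A^2$, $\beta=(\text{unit})\cdot AL$ and $g=L^3+\theta A$ for some $A,L,\theta\in R$.
\end{enumerate}
\end{thm}

We prove Theorems \ref{thm:local} and \ref{thm:exist} in Sections \ref{sec:local} and \ref{sec:global} respectively.

\subsection{Algebraization}\label{subsec:alg}

In this subsection we deduce Theorem \ref{thm:main} from Theorem \ref{thm:exist} and Lemma \ref{lem:roots} of the appendix.

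\begin{proof}[Proof of Theorem \ref{thm:main}]
Two topological rank three bundles with the same Chern classes are isomorphic over $\PP^3$, where rank three is in the stable range. The isomorphism extends over $\PP^4$ because $\pi_7(U(3))=0$ \cite{MT}. So it suffices to prove the first assertion. If $p$ has a multiple root, then all its roots are integers and a sum of line bundles will do. Assume that the roots are distinct.

We first choose the type. In doing so we translate $p$ modulo $4$, modulo $3$, and modulo one more prime; these translations can be made simultaneously.

By \eqref{eqn:S}, $p\equiv(z+c_1)(z+c_2)^2\pmod2$. If $c_1+c_2$ is odd, put $\epsilon=2$. The simple root lifts modulo $4$, and we translate it to $0$. Then $c_1$ is even, $c_2$ is odd and $4\mid c_3$, and \eqref{eqn:S} gives $p[0,1]=1-c_1+c_2\equiv0\pmod4$. If $c_1+c_2$ is even, put $\epsilon=1$ and translate so that all $c_i$ are even. Then $4\mid c_2$ by hypothesis, and $4\mid c_3$ by \eqref{eqn:S}. In both cases
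\begin{equation}\label{eqn:two}
c_1\text{ is even},\qquad p(0)\equiv p[0,\epsilon-1]\equiv0\pmod4 .
\end{equation}

If $3\mid c_1$, put $j=1$. Then $c_2\equiv0$ or $-1\pmod3$ by \eqref{eqn:S}. If $3\nmid c_1$, put $j=0$. In that case \eqref{eqn:S} determines $c_3$ modulo $3$ from $c_1$ and $c_2$, which leaves six polynomials modulo $3$. They must be the six polynomials $(z-a)^2(z-b)$ with $a\ne b$. We translate so that $p(0)\equiv p(-1)\equiv0\pmod3$.

Choose a prime $\ell\ge20$ with $\ell\equiv\epsilon\pmod3$ modulo which $p$ has a root. Such primes exist by Chebotarev's theorem, applied to the identity or to complex conjugation in the splitting field of $(z^3-1)p(z)$. Translate so that $\ell\mid p(0)$, and put $n=3^{1-j}\cdot2\ell/\epsilon$. Then $(\epsilon,j,n)$ is a type.

Let $(s_1,s_2)\in\mathbf R^2$. Lemma \ref{lem:roots} gives integers $d\to\infty$ and $e_1,e_2$ such that $(e_1/d,e_2/d)\to(s_1,s_2)$, the number $d$ divides $p(e_1)$ and $p[e_1,e_2]$, and
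\begin{gather*}
d\equiv1,\qquad e_1\equiv0\pmod{12\ell},\\
e_2\equiv\epsilon-1\pmod4,\qquad e_2\equiv-j(1+c_2)\pmod3,\qquad e_2\equiv0\pmod\ell .
\end{gather*}
Then the following are integers:
\[
e_3=c_1+2d-e_1-e_2,\quad h=\frac{p[e_1,e_2]}{2d},\quad\lambda=\frac{p(e_1)}{2dn},\quad\nu=\frac{e_2-e_1}{n},\quad\kappa=h-\nu .
\]
The monic cubics $p$ and $\prod(z-e_i)+2dq$ have the same coefficient of $z^2$, the same value at $e_1$, and the same divided difference at $e_1,e_2$. So they are equal.

We check Table \ref{table}. By \eqref{eqn:two}, $h$ is even, and hence so is $t=c_1+2d-e_1-2e_2+h$. If $\epsilon=1$ then $\nu$ is even. If $\epsilon=2$ then $\nu$ is odd and $\lambda$ is even. Modulo $3$ we have $2h\equiv e_2^2-c_1e_2+c_2$. If $j=0$, this gives $r\equiv c_1+1+c_2\equiv-p(-1)\equiv0$. If $j=1$, it gives $h\equiv1-e_2$ for both possible values of $c_2$. Hence $t\equiv2+e_2+h\equiv0$ and $r\equiv h-1\equiv-e_2\equiv\nu$.

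It remains to choose $(s_1,s_2)$. As $d\to\infty$,
\[
\frac hd\to h_0=\frac{s_1^2+s_1s_2+s_2^2}{2},\qquad
\frac\kappa d\to\kappa_0=h_0-\frac{s_2-s_1}{n},\qquad
\frac{\lambda}{d^2}\to\lambda_0=\frac{s_1^3}{2n}.
\]
At $(s_1,s_2)=(0,2/n)$ we have $h_0=2/n^2$, and the left side of \eqref{eqn:size} is $o(d)$. Also $\partial\kappa_0/\partial s_2=1/n$ there, so $(s_1,\kappa_0)$ are local coordinates centered at this point. Arbitrarily close to it there are thus points with $\kappa_0>0$ and $\lambda_0=\frac78\kappa_0^2$. For such a point and large $d$ we obtain numerical data satisfying \eqref{eqn:size}, and Theorem \ref{thm:exist} applies.
\end{proof}

\begin{rem}\label{rem:limit}
Below, $q$ will be the Chern polynomial of a rank two bundle $K$ on $\PP^3$, so $c_1(K)c_2(K)$ is even. Suppose that $p=\prod(z-e_i)+2dq$ satisfies \eqref{eqn:S} and has $\Delta\equiv2\pmod4$. After a translation all $e_i$ are even and $c_2\equiv c_3\equiv2\pmod4$. This forces $c_1(K)$ and $c_2(K)$ to be odd, a contradiction. So our monads cannot reach the last class. That class does contain algebraic bundles, for instance Tango's.
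\end{rem}

\section{Construction of the monads}\label{sec:monads}

Fix a type and numerical data satisfying \eqref{eqn:size}, with $\eta$ small in terms of $n$. We write $a\approx b$ if $|a-b|/h$ is at most $\eta$ times a constant depending only on $n$. Thus
\[
\nu\approx h,\qquad e_2\approx nh,\qquad t\approx(n-1)^2h,\qquad r\approx\tfrac12(n-2)^2h .
\]

\subsection{Preliminaries}

Take general forms $a_i,b_i$ on $\PP^3$, for $1\le i\le4$, of positive degrees with
\[
\epsilon\deg a_i+\deg b_i=\kappa,\qquad \sum_i\epsilon\deg a_i\deg b_i=\lambda .
\]
To find such degrees, write $4(\kappa^2-\lambda)=\sum_{i=1}^4\mu_i^2$ with $\mu_i\equiv\kappa\pmod{2\epsilon}$, and put $\deg a_i=(\kappa-\mu_i)/2\epsilon$. For $\epsilon=1$ this is possible by the four squares theorem. For $\epsilon=2$ it is possible because a positive integer congruent to $4$ modulo $8$ is a sum of four odd squares. We have $|\mu_i|<\kappa$ because $\lambda>\frac34\kappa^2$.

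Let $C$ be the disjoint union of the curves $\{a_i^\epsilon=b_i=0\}$. It has degree $\lambda$, its reduction $C_0$ is smooth, and the ideal sheaves $I_C$ and $I_{C_0}$ are generated by forms of degree $4\kappa$. Put
\[
\Pi=(a_1a_2a_3a_4)^\epsilon\in I_C,\qquad U=\{\Pi\neq0\}.
\]
We call a homogeneous element of $\C[x_0,\dots,x_3][1/\Pi]$ \emph{tame} if the power of $\Pi$ in its denominator is bounded in terms of $n$ alone.

Let $H\in I_C$ be a general form of degree $h$, and let $S=\{H=0\}$. Then $S$ is smooth off $C$ by Bertini's theorem. A general section of a globally generated rank two bundle on a curve has no zeros, so $H$ is a minimal generator of $I_C$ at every point of $C$. Hence $C$ is a Cartier divisor on $S$. At the generic points of $C$ we have $I_C=(H,\Pi)$, and $S$ is smooth there. So $S$ has finitely many singular points and is normal. Every section of $\OO_S(m)$ is the restriction of a form.

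The normal bundle of $C$ in $\PP^3$ has determinant $\OO_C(\kappa)$, so $\OO_S(C)|_C\cong\OO_C(-\nu)$. Since $H^1(\OO_S(\nu))=0$, there is a section $\rho$ of $\OO_S(C)(\nu)$ with no zeros on $C$. We regard $\rho$ as a homogeneous rational function of degree $\nu$ on $S$ with polar divisor $C$. For a form $Z\in I_C$ we write
\begin{itemize}
\item $Z'$ for a form that equals $\rho Z$ on $S$;
\item $\overline Z$ for $Z|_S$ regarded as a section of a twist of $\OO_S(-C)$.
\end{itemize}
We extend $\rho$ to $U$ as the tame function $\Pi'/\Pi$.

Define $K$ by the exact sequence
\[
0\to K\to\OO(e_1)v_1\oplus\OO(e_2)v_2\xrightarrow{(\rho^n,\,1)}\OO_S(nC)(e_2)\to0 .
\]
It is a rank two bundle on $\PP^3$ with $c_1(K)=e_1+e_2-h$. The image of $K\to\OO(e_1)$ is the twisted ideal sheaf of the curve $nC\subset S$, so $c_2(K(-e_1))=n\lambda$. Hence $K$ has Chern polynomial $q$. Over $U$ it has the basis
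\[
k_1=Hv_2,\qquad k_2=v_1-\rho^nv_2 .
\]
If $Z\in I_C^n$ and $Z^+$ are forms with $Z^+=\rho^nZ$ on $S$, we obtain a map
\[
\langle Z,Z^+\rangle:K\to\OO(\deg Z+e_2-h),\qquad \xi_1v_1+\xi_2v_2\mapsto(Z^+\xi_1+Z\xi_2)/H .
\]
It takes the value $Z$ on $k_1$ and the tame value $(Z^+-\rho^nZ)/H$ on $k_2$.

\subsection{Two functionals on $K$}

\begin{prop}\label{prop:forms}
There are forms $B,P,P^+$, with $B^2$ and $P$ in $I_C^n$ of degrees $t$ and $r$ and with $P^+=\rho^nP$ on $S$, and there are tame functions
\[
g\equiv B,\qquad \beta\equiv(P^+-\rho^nP)/H\pmod H,
\]
with the following properties.
\begin{enumerate}
\item Regarded as sections of twists of $\OO_S(-nC)$, the forms $B^2$ and $P$ have a finite set $\Lambda$ of common zeros, and $\Lambda\subset U$.
\item $\tilde g=\Pi g$ is a form prime to $P$. There is an $N$, depending only on $n$, such that $\Pi^N\in(P^2,\tilde g^3)$ at the generic point of every irreducible curve in $\{\Pi=0\}$.
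\item Condition \eqref{eqn:star} holds on $U$. In the completed local ring of $\PP^3$ at any point of $\Lambda$, one of the conditions {\rm(I)} and {\rm(II)} holds.
\end{enumerate}
\end{prop}

\begin{proof}
We choose several forms in succession, each general with respect to the earlier ones. Each moves in a linear system with no base points off $C$, so it avoids any finite set of points off $C$ that is already determined.

\emph{Step 1: two auxiliary forms.} If $j=0$, put $Y=Y'=1$ and go to Step 2.

Suppose $j=1$. Let $\psi$ be a general form of degree $3h$. It meets $C_0$ transversally at smooth points of $S$, which we call the \emph{marked points}. The forms $Z\in I_C$ of degree $4\kappa$ and the corresponding $Z'$ have degree at most $2h$ and have no common zero. So the ideal they generate contains every form of degree at least $8h$, and in particular $\psi^3$. It follows that there is a form $Y\in I_C$ of degree $9h-\nu$ with $Y'=\psi^3$ on $C$.

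Add to $Y$ a general element of $I_C^2$ and a general multiple of $H$. Then:
\begin{itemize}
\item near each marked point, $Y'-\psi^3$ is a local equation for $C$ on $S$;
\item $(Y,\Pi)=I_C$ at the generic points of $C$;
\item the curve $S\cap\{Y'=0\}$ meets $\{\Pi=0\}$ in a finite set.
\end{itemize}
For the last statement, note that this curve is $\{\overline Y=0\}\cup\{\rho=0\}$. The second part is disjoint from $C$, whereas every curve in $\{a_i=0\}$ meets $\{b_i=0\}$.

Let $L_1$ be $\psi$ plus a general element of $I_C$, and put $X=L_1^3-Y'\in I_C$. At a marked point $L_1^3-\psi^3$ lies in $\m I_C$, so $\overline X$ does not vanish there.

\emph{Step 2: the forms $B$ and $P$.} Choose in order a general $\Psi\in I_{C_0}$ of degree $4\kappa$, a general form $G_1$, a general $\Phi\in I_C$ of degree $4\kappa$, and a general form $F_1$. Put
\[
i=(n-2j)/3,\qquad F=\Phi^iF_1,\qquad P=F^3Y^2 .
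\]
If $j=0$, put $B=g=\Psi^{\epsilon n/2}G_1$. If $j=1$, put
\[
G=\Psi^{\epsilon(n-2)/6}G_1,\qquad L=L_1G,\qquad B=XG^3,\qquad g=L^3-\rho YG^3 .
\]
The degrees of $F_1$ and $G_1$ are determined by $\deg P=r$ and $\deg B=t/2$. They are integers by Table \ref{table}, and they are positive because $n\ge20$. Since $\Psi^\epsilon\in I_C$, both $B^2$ and $P$ lie in $I_C^n$.

Suppose $j=1$. The scheme $\Xi=\{H=Y'=L=0\}$ is finite, and its only points outside $U$ are the marked points. At a marked point, the ideals $(Y',L_1)$ and $(Y',\Psi)$ of $\OO_S$ have colengths $\epsilon$ and $3$. So $\Xi$ has length $\epsilon n/2\le n$ there.

We prove (1). Let $\Gamma\subset S$ be the zero set of $B^2$ as a section of a twist of $\OO_S(-nC)$. It is the union of the zero sets of $\overline{\Psi^\epsilon}$, of $G_1$, and, if $j=1$, of $\overline X$. It meets $\{\Pi=0\}$ in a finite set and contains no marked point. If $j=1$, the only zeros of $\overline Y$ on $C$ are the marked points, and $B=L^3$ where $Y'=0$. So $\Gamma\cap\{\overline Y=0\}\subset\Xi\cap U$. Finally, $\overline\Phi$ and $F_1$ move in systems with no base points on $S$. So they have finitely many zeros on $\Gamma$, and $\Pi Y\ne0$ at these zeros. This proves (1), and shows that exactly one of $F$ and $Y$ vanishes at each point of $\Lambda$.

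\emph{Step 3: proof of (2).} On $S$ we have $\tilde g=\Pi B$, so the only curves of $S$ on which both $P$ and $\tilde g$ vanish are the components of $C_0$. A common factor would thus cut out on $S$ an ample divisor supported on $C$. This is impossible, since $\OO_S(C)|_C$ is negative.

The form $P$ is a product of copies of $\Phi$, $F_1$ and $Y$. The form $\tilde g$ is a product of copies of $\Psi$, $G_1$ and $\tilde X$, where $\tilde X=\Pi$ if $j=0$ and $\tilde X=\Pi L_1^3-\Pi'Y$ if $j=1$. The numbers of factors are bounded in terms of $n$. So it suffices to show that $\Pi\in(f_1,f_2)$ at the generic point of the given curve, for each factor $f_1$ of $P$ and each factor $f_2$ of $\tilde g$. This is clear if $f_2=\Pi$.

Suppose that the curve is a component of $C_0$. Then $F_1$, $G_1$, $L_1$ and $\Pi'$ are units there. Any two of $Y,\tilde X,\Pi,\Phi$ generate $I_C$ when $j=1$. The form $\Psi$ generates the maximal ideal together with $\Phi$, and also together with $Y$ when $j=1$. This gives the claim, and it shows that no $a_i$ divides $Y$ or $\tilde X$ when $j=1$. For the other curves, we have $(Y,\tilde X)=(Y,\Pi L_1^3)$ when $j=1$, and $L_1$ vanishes on no component of $\{Y=\Pi=0\}$. For each remaining pair, the form chosen later does not vanish on any curve off $C$ on which the earlier form and $\Pi$ both vanish.

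\emph{Step 4: the function $\beta$.} Put $F'=(\Phi')^iF_1$, and write $F'=\rho^iF+H\dot F$ and $Y'=\rho^jY+H\dot Y$ with $\dot F,\dot Y$ tame. We take
\[
P^+=(F')^3(Y')^2+HF^2YT
\]
for a form $T$ to be chosen. Then $(P^+-\rho^nP)/H\equiv F^2Y(T+\omega)\pmod H$, where
\[
\omega=3\rho^{2i+2j}Y\dot F+2\rho^{3i+j}F\dot Y
\]
is tame. The degree of $T$ is
\[
\deg T=n\nu-h+\tfrac13(r+\deg Y)\approx\tfrac16(n^2+2n-2)h+\tfrac13\deg Y .
\]
If $j=0$, take $T$ general and put $J=T+\omega$.

If $j=1$, then $\deg L\approx\frac16(n-1)^2h$, so $\deg T\ge h+9h+\deg L$. Forms of degree $\deg T$ therefore surject onto the functions on the complete intersection $\Xi$. Choose $T_0$ so that $T_0+\omega$ vanishes on the scheme $\Xi\cap U$. After multiplication by a power of $\Pi$ bounded in terms of $n$, it becomes a form vanishing on all of $\Xi$, by the bound on lengths in Step 2. That form lies in the ideal $(H,Y',L)$. Hence
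\[
T_0+\omega\equiv\omega_1L+\omega_2Y\pmod H
\]
with $\omega_1,\omega_2$ tame. Put $T=T_0+T_1L+T_2Y$ with $T_1,T_2$ general forms, and put
\[
J=(\omega_1+T_1)L+(\omega_2+T_2)Y .
\]

In both cases set $\beta=F^2YJ$. Then $\beta^2=\gamma P$ with $\gamma=FJ^2$. Since $J^3\in(Y,g)$ on $U$, we have $\beta\gamma=F^3YJ^3\in(P,g)$. This is \eqref{eqn:star}.

In a completed local ring, units have roots of all orders. At a point of $\Lambda$ where $F=0$, both $Y$ and $J$ are units, and (I) holds with $f=FY^{2/3}$. At a point of $\Lambda$ where $Y=0$, both $F$ and $\omega_1+T_1$ are units. There (II) holds with $A=F^{3/2}Y$, and with $J/(\omega_1+T_1)$ in the role of $L$.
\end{proof}

\subsection{The monad}

Let $o=(0:0:0:0:1)\in\PP^4$. We pull everything back along the projection $\PP^4\setminus\{o\}\to\PP^3$ without changing notation. Put $Q=g^2$, $e_4=e_3+h-d$ and $W=\bigoplus_{i=1}^3\OO(e_i)v_i$. Choose $(B^2)^+$ arbitrarily, and let
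\[
\tau=\langle B^2,(B^2)^+\rangle:K\to\OO(e_3),\qquad w=\langle P,P^+\rangle:K\to\OO(e_4).
\]
The inclusion of $K$ and $\tau$ together define $\iota:K\to W$. The exterior product with $\Lambda^2\iota$ gives a map $D:W\to\OO(e_3+h)$ with $D\iota=0$. We fix its sign so that $D(v_3)=H$; then $D(v_2)=-B^2$. Let $\delta$ be a form of degree $d$ on $\PP^4$ with $\delta(o)\ne0$, and consider the complex
\begin{equation}\label{eqn:monad}
K\xrightarrow{\ (\iota,\,w,\,\delta)\ }W\oplus\OO(e_4)\oplus K(d)\xrightarrow{\ (D,\,\delta,\,-w)\ }\OO(e_4+d).
\end{equation}
Let $\BB$ be the finite set of points over $\Lambda$ at which $\delta=0$.

\begin{lem}\label{lem:monad}
Off $\BB\cup\{o\}$, the complex \eqref{eqn:monad} is a monad. Its cohomology extends to a rank three bundle $\FF$ on $\PP^4\setminus\BB$. On a general hyperplane, $\FF(-d)$ has Chern polynomial $\prod_{i=1}^3(z-e_i)+2dq(z)$.
\end{lem}

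\begin{proof}
Where $\delta\ne0$, the complex is a monad whose cohomology is identified with $W$ by $\xi\mapsto(\xi,-D(\xi)/\delta,0)$. So the cohomology extends over $o$.

Off $S$, the map $\iota$ is injective on fibers. At a point of $S$, the kernel of the fiber map $K\to\OO(e_1)\oplus\OO(e_2)$ is spanned by $Hv$, where $v$ maps to a generator of $\OO_S(nC)(e_2)$. The values of $\tau$ and $w$ on $Hv$ are those of $B^2$ and $P$ as sections of twists of $\OO_S(-nC)$. So $(\iota,w)$ is injective on fibers off $\Lambda$. Where it is injective, either $D\ne0$ or $w\ne0$. This proves the first two assertions.

Write $p_W(z)=\prod_{i=1}^3(z-e_i)=(z-e_4-d)q(z)+az+b$. The Chern polynomial of $\FF(-d)$ is the polynomial part of
\[
\frac{p_W(z+d)\,(z+d-e_4)\,q(z)}{q(z+d)\,(z-e_4)}
=(z+d-e_4)q(z)+\bigl(a(z+d)+b\bigr)\Bigl(1-\frac dz+O(z^{-2})\Bigr).
\]
This polynomial part is $(z+d-e_4)q(z)+az+b=p_W(z)+2dq(z)$.
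\end{proof}

We now put the monad in a standard form over $U$, using homogeneous functions as coordinates. Write $B^2=Q+H\chi$ and $w(k_2)=\beta+H\chi'$, with $\chi,\chi'$ tame. Cancel $k_2$ against its image in \eqref{eqn:monad}. What remains of the middle term has the basis
\[
v_2+\chi v_3,\qquad v_3,\qquad 1\in\OO(e_4),\qquad k_1,\qquad -k_2-\chi'v_3,
\]
where now $k_1,k_2\in K(d)$. In the corresponding coordinates $z_1,\dots,z_5$, the two maps of the monad are
\begin{equation}\label{eqn:standard}
(H,\ Q,\ P,\ \delta,\ 0)^T\qquad\text{and}\qquad(-Q,\ H,\ \delta,\ -P,\ \beta).
\end{equation}
Consider the functionals
\[
\zeta_1=Pz_2-Qz_3,\qquad\zeta_2=z_5,\qquad\zeta_3=\frac{z_1}{P}-\frac{Hz_3}{P^2},\qquad\zeta_3'=-\frac{z_4}{Q}+\frac{\delta z_2}{Q^2}.
\]
Then $(\zeta_1,\zeta_2,\zeta_3)$ is a basis of $\FF^*$ on $U\cap\{P\ne0\}$, and $(\zeta_1,\zeta_2,\zeta_3')$ is a basis on $U\cap\{g\ne0\}$. The relation $Qz_1+Pz_4=Hz_2+\delta z_3+\beta z_5$ gives
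\begin{equation}\label{eqn:transition}
\zeta_3=\zeta_3'+\frac{\beta}{Pg^2}\,\zeta_2+\Bigl(\frac{H}{P^2g^2}-\frac{\delta}{Pg^4}\Bigr)\zeta_1 .
\end{equation}
So over $U$, the transition matrix of $\FF^*$ is the matrix in \eqref{eqn:M}, with $x=H$, $y=\delta$ and $u=0$.

\section{Proof of the Local Smoothing theorem}\label{sec:local}

The matrix in \eqref{eqn:M} has determinant one. So the determinant of any three elements of $M$ lies in $R[1/P]\cap R[1/g]=R$, and by Cramer's rule the three elements form a basis wherever it is a unit. We will exhibit such triples.

Call $m=(\phi_2,\phi_3)\in R[1/P]\oplus R$ a \emph{pair} if $\phi_2+\beta\phi_3/Pg^2\in R[1/g]$. Pairs form an $R$-module. Put
\[
[m]=\frac{2u}{Pg}\,\phi_2+\Bigl(\frac{x}{P^2g^2}-\frac{y}{Pg^4}+\frac{u\beta}{P^2g^3}\Bigr)\phi_3,
\]
and write $\equiv$ for congruence modulo $R[1/P]+R[1/g]$. A pair $m$ lifts to an element $(\phi_1,\phi_2,\phi_3)$ of $M$ exactly when $[m]\equiv0$. We will use the following pairs:
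\begin{align*}
m_0&=(1,0),& [m_0]&=\frac{2u}{Pg},\\
m_1&=(0,P),& [m_1]&\equiv\frac{x}{Pg^2}+\frac{u\beta}{Pg^3},\\
m_2&=(-\beta/P,\ g^2),& [m_2]&\equiv-\frac{y}{Pg^2}-\frac{u\beta}{P^2g},\\
m_3&=(0,\beta g),& [m_3]&=\frac{x\beta}{P^2g}-\frac{y\beta}{Pg^3}+\frac{u\gamma}{Pg^2},\\
m_4&=ym_1+xm_2+um_3,& [m_4]&\equiv\frac{u^2\gamma}{Pg^2}.
\end{align*}

\subsection{Primes containing $u$ but not $y$}

Write $\beta\gamma=\gamma_1P+\gamma_2g$. Then
\[
[gm_2]\equiv-\frac{y}{Pg},\qquad[ym_4+u^2\gamma m_2]\equiv-\frac{u^3\beta\gamma}{P^2g}\equiv-\frac{u^3\gamma_1}{Pg}.
\]
So the pairs
\[
g^2m_2,\qquad ym_0+2ug\,m_2,\qquad y^2m_4+u^2y\gamma\,m_2-u^3\gamma_1g\,m_2
\]
lift to $M$. This computation is valid with $u$ an indeterminate over $R$. We can choose the lifts so that at $u=0$ they are the rows of
\[
\begin{pmatrix}
y/P-xg^2/P^2&-\beta g^2/P&g^4\\
0&y&0\\
-x^2y^2/P^2&-xy^2\beta/P&y^2(yP+xg^2)
\end{pmatrix}.
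\]
This matrix has determinant $y^5$. So the determinant of the lifts lies in $y^5+uR$, which proves the first assertion.

For the second assertion, we may absorb the unit in $\beta$ by rescaling $\phi_2$ and $u$. It then suffices to find three elements with unit determinant in the two universal cases, since these specialize to $R$.

\subsection{Case (I)}

Here $R=\C[f,g,x,y,u^{\pm1}]$, $P=f^3$, $\beta=f^2$ and $\gamma=f$. There is a further pair $m=(0,f)$, with
\[
[m]=\frac{x}{f^5g^2}-\frac{y}{f^2g^4}+\frac{u}{f^3g^3}.
\]
We have
\[
[m_4]\equiv\frac{u^2}{f^2g^2},\qquad[f^3m]\equiv\frac{x}{f^2g^2},\qquad[g^2m+fm_2]\equiv-\frac{2y}{f^2g^2}.
\]
Hence the pairs
\[
f^3m-\frac{x}{u^2}m_4,\qquad gm_2+\frac{y}{2u}m_0,\qquad g^2m+fm_2+\frac{2y}{u^2}m_4
\]
lift to $M$. Give $f,g,x,y,u$ the weights $2,3,1,1,0$. The matrix in \eqref{eqn:M} and the three pairs are homogeneous. Each pair has a unique homogeneous lift, because $\phi_1$ has negative weight. At $x=y=0$ the lifts are the rows of
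\[
\begin{pmatrix}0&0&f^4\\ u/f^4&-g/f&g^3\\ 0&-1&2fg^2\end{pmatrix},
\]
which has determinant $-u$. The determinant of the lifts is thus an element of $R$ of weight zero, so it equals $-u$.

\subsection{Case (II)}

Here $R=\C[A,L,\theta,x,y,u^{\pm1}]$, $g=L^3+\theta A$, $P=A^2$, $\beta=AL$ and $\gamma=L^2$. There are further pairs $m=(0,A)$ and $m'=(-1/A,\ gL^2)$. Using $L^3=g-\theta A$, we find
\[
[m]=\frac{x}{A^3g^2}-\frac{y}{Ag^4}+\frac{uL}{A^2g^3},\qquad
[m']=\frac{xL^2}{A^4g}-\frac{yL^2}{A^2g^3}-\frac{u}{A^3g}-\frac{u\theta}{A^2g^2}.
\]
Put $m_5=L^2m_1-(x/u^2)m_4$. Then
\begin{gather*}
[m_5]\equiv\frac{u}{Ag^2},\qquad[Am_1]\equiv\frac{x}{Ag^2},\qquad[gm']\equiv-\frac{yL^2}{A^2g^2}-\frac{u\theta}{A^2g},\\
[gL^2m]=\frac{xL^2}{A^3g}-\frac{yL^2}{Ag^3}+\frac{u}{A^2g}-\frac{u\theta}{Ag^2},\qquad
[ym_1+xm_2]\equiv\frac{uyL}{Ag^3}-\frac{uxL}{A^3g}.
\end{gather*}
Hence the pairs
\begin{gather*}
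Am_1-\frac xu m_5,\qquad gm'+\frac{y}{u^2}m_4+\frac\theta2m_0,\\
gL^2m+\frac Lu(ym_1+xm_2)-\frac12m_0+\theta m_5
\end{gather*}
lift to $M$. Give $A,L,\theta,x,y,u$ the weights $5,2,1,1,3,0$. As before, each pair has a unique homogeneous lift. At $\theta=x=y=0$ the lifts are the rows of
\[
\begin{pmatrix}0&0&A^3\\ u/A^3&-g/A&g^2L^2\\ 0&-1/2&AgL^2\end{pmatrix}.
\]
By homogeneity, the determinant of the lifts is $-u/2$. This proves Theorem \ref{thm:local}.\qed

\section{Proof of the Existence theorem}\label{sec:global}

We deform $\FF^*$ by making $u$ nonzero in \eqref{eqn:M}. That description is available only over $U$. We will take $u$ divisible by a high power of $\Pi$, so that the deformation is trivial at points of codimension two outside $U$. Points of higher codimension are handled by the following standard lemma (compare \cite{SGA2} and \cite{H64}).

\begin{lem}\label{lem:lefschetz}
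Let $(R,\m)$ be a regular local ring of dimension at least $4$, let $s\in\m\setminus\m^2$, and let $M$ be a finitely generated reflexive $R$-module. If $M/sM$ restricts to a trivial bundle on the punctured spectrum of $R/sR$, then $M$ is free.
\end{lem}

\begin{proof}
Since $\dim R/sR\ge3$, the hypothesis gives $H^2_\m(M/sM)=0$. So $s$ acts surjectively on $H^2_\m(M)$. This module has finite length by local duality, because $M$ is reflexive. Hence it is zero. Since $H^0_\m(M)=H^1_\m(M)=0$ as well, $M/sM$ has depth at least two. It therefore equals its module of sections over the punctured spectrum, which is free. So $M$ is free.
\end{proof}

In the coordinates of \eqref{eqn:standard}, define an endomorphism $\Theta$ of $\FF$ over $U$, of nonzero degree, by
\[
\Theta(z)=\zeta_1(z)\cdot(P\beta,\ 0,\ 0,\ Q\beta,\ 2PQ)^T .
\]
The displayed vector is killed by the second map of the monad, and $\zeta_1,\zeta_2,\zeta_3$ take the values $0$, $2PQ$, $\beta$ on it. In particular $\Theta^2=0$.

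At the generic points of $\{\Pi=0\}$, both $H$ and $\delta$ are units and $\FF\cong W$. The changes of basis leading to \eqref{eqn:standard}, and their inverses, have tame entries up to powers of $H$. So the poles of $\Theta$ along $\{\Pi=0\}$ have order bounded in terms of $n$. Fix $N$, depending only on $n$, such that $\Pi^N\Theta$ extends over $\PP^4\setminus\BB$ and Proposition \ref{prop:forms}(2) holds.

The entry of $u\Theta/P^2g^3$ that maps the second coordinate to the fifth is $2u/g$. It goes from $\OO(e_3)$ to $\OO(e_1+d)$. So $u\Theta/P^2g^3$ has degree zero when
\[
\deg u=e_1+d-e_3+t/2\approx h/2 .
\]
Since $\deg\Pi<4\kappa\le4\eta h$, this degree exceeds $2N\deg\Pi$ if $\eta$ is small in terms of $n$. We may therefore take
\[
u=s\,\Pi^{2N}u_0,
\]
where $s$ is the coordinate on $\Aff^1$ and $u_0$ is a form with no zeros on $\BB$. Then
\begin{equation}\label{eqn:glue}
1+\frac{u\,\Theta}{P^2g^3}=1+\frac{s\,u_0\,\Pi^{N+3}}{P^2\tilde g^3}\,(\Pi^N\Theta)
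\end{equation}
is an automorphism of $\FF$ over $\{P\tilde g\ne0\}\times\Aff^1$.

The set $\Sigma=\{P=\tilde g=0\}\subset\PP^4$ is the cone over a curve, and it contains $\BB$. Glue the pullbacks of $\FF^*$ to $\{P\ne0\}\times\Aff^1$ and to $\{\tilde g\ne0\}\times\Aff^1$ by the transpose of \eqref{eqn:glue}. Let $\MM$ be the reflexive extension of the resulting bundle to $\PP^4\times\Aff^1$. Its restriction to $(\PP^4\setminus\Sigma)\times\{0\}$ is $\FF^*$. The transpose of \eqref{eqn:glue} adds
\[
\Bigl(\frac{2u}{Pg}\phi_2+\frac{u\beta}{P^2g^3}\phi_3\Bigr)\zeta_1
\]
to $\sum\phi_i\zeta_i$. Together with \eqref{eqn:transition}, this shows that over $U\times\Aff^1$ the sheaf $\MM$ is given by the module $M$ of \eqref{eqn:M}, with $x=H$ and $y=\delta$.

We now show that $\MM$ is free at $(\xi,0)$ for every scheme-theoretic point $\xi\in\PP^4\setminus\BB$. This is clear if $\xi\notin\Sigma$.

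Suppose that $\xi$ is a generic point of $\Sigma$. Then $\delta(\xi)\ne0$, because the closure of $\xi$ contains $o$. If $\xi\in U$, then $\MM$ is free at $(\xi,0)$ by the first part of Theorem \ref{thm:local}. If $\xi\notin U$, then $\Pi^N\in(P^2,\tilde g^3)$ near $\xi$. Since $\Theta^2=0$, the automorphism \eqref{eqn:glue} then factors near $\xi$ into an automorphism defined on $\{P\ne0\}$ and one defined on $\{\tilde g\ne0\}$. So $\MM$ is isomorphic there to the pullback of $\FF^*$.

Suppose that the claim fails, and choose $\xi$ of least codimension at which it does. That codimension is at least three. On the punctured spectrum of $\OO_{\PP^4,\xi}$, the sheaf $\MM/s\MM$ is locally free and agrees with $\FF^*$ off $\Sigma$. It is therefore isomorphic to $\FF^*$, which is trivial there. Lemma \ref{lem:lefschetz} shows that $\MM$ is free at $(\xi,0)$, a contradiction.

Next let $\xi\in\BB$, and let $R$ be the completed local ring of $\PP^4\times\Aff^1$ at $(\xi,0)$. In $R$, the element $u$ is $s$ times a unit. By Proposition \ref{prop:forms}(3) and the second part of Theorem \ref{thm:local}, $\MM\otimes R[1/s]$ is free.

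Thus any irreducible component of the non-free locus of $\MM$ that meets $\PP^4\times\{0\}$ is contained in $\BB\times\{0\}$. Since $\PP^4$ is proper, the other components lie over finitely many nonzero values of $s$. So the restriction $\MM_s$ to $\PP^4\times\{s\}$ is a vector bundle for general $s$. On a general hyperplane, $\MM$ gives a connected family of vector bundles joining $\FF^*$ to $\MM_s$. By Lemma \ref{lem:monad}, the bundle $\MM_s^*(-d)$ has the required Chern polynomial. This proves Theorem \ref{thm:exist}.\qed

\appendix
\section{Roots of a cubic to large moduli}

The distribution of roots of polynomial congruences was studied by Hooley \cite{Hoo}, and Kowalski and Soundararajan \cite{KS} explain its source in the Chinese remainder theorem. We need only a density statement, with congruence conditions, and this has a short direct proof.

\begin{lem}\label{lem:roots}
Let $p\in\Z[z]$ be a monic cubic with distinct roots. Let $m\ge1$, $\alpha_1,\alpha_2\in\Z$ and $(s_1,s_2)\in\mathbf R^2$. There is a sequence of integer triples $(d,e_1,e_2)$, with $d\to\infty$ and $(e_1/d,e_2/d)\to(s_1,s_2)$, such that
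\[
d\equiv1,\quad e_i\equiv\alpha_i\pmod m,\qquad p(e_1)\equiv p[e_1,e_2]\equiv0\pmod d .
\]
\end{lem}

\begin{proof}
Let $k$ be the splitting field of $(z^m-1)p(z)$. Call a prime \emph{good} if it splits completely in $k$ and divides neither $m$ nor the discriminant of $p$. A good prime is $1$ modulo $m$, and $p$ has three distinct roots $r_1,r_2,r_3$ modulo it.

Fix $J$, and take distinct good primes $\ell_1,\dots,\ell_{2J}>4^J$ with product $v$. The field $k$ is unramified at these primes, so it is linearly disjoint from the $v$th cyclotomic field. By Chebotarev's theorem, every invertible class modulo $v$ contains a good prime $\ell_0$. Put $d=\ell_0v$. For every integer $e$,
\[
\frac{e}{md}\equiv\frac{e}{m}+\sum_{i=0}^{2J}\frac{w_ie}{\ell_i}\pmod1,
\]
where $w_i$ is the inverse of $md/\ell_i$ modulo $\ell_i$. By the choice of $\ell_0$, we can give $w_1,\dots,w_{2J}$ any nonzero values.

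Require $(e_1,e_2)\equiv(\alpha_1,\alpha_2)$ modulo $m$, and $(e_1,e_2)\equiv(r_1,r_2)$ modulo $\ell_0$. For $1\le i\le J$, allow $(e_1,e_2)$ to be either $(r_1,r_2)$ or $(r_3,r_2)$ modulo $\ell_i$, and either $(r_1,r_2)$ or $(r_1,r_3)$ modulo $\ell_{J+i}$. Every such choice satisfies the required congruences.

Changing the choice at $\ell_i$ adds $w_i(r_3-r_1)/\ell_i$ to $e_1/md$ modulo $1$, and does not affect $e_2$. Choose $w_i$ so that this number is within $4^{-J}$ of $2^{-i}$ modulo $1$. Treat $\ell_{J+i}$ and $e_2$ in the same way. By binary expansion, the resulting points $(e_1/md,e_2/md)$ come within $2^{-J}+J4^{-J}$, in each coordinate, of any given point of $\mathbf R^2/\Z^2$. Adjust $e_1$ and $e_2$ by multiples of $md$, and let $J\to\infty$.
\end{proof}

\end{document}
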